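\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\at}{\widetilde{\alpha}}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\nobreak\bigskip\noindent}
\begin{document}
\title[Uniform exponents in three variables]
{Uniform exponents of real analytic functions\\ in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
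\begin{abstract} Let $f$ be a real analytic germ in at most three variables. We show that the integral of $|f|^{-\de}$ is stable under real analytic perturbations exactly when $\de$ is smaller than the complex log canonical threshold. We also show that the best exponent in uniform estimates for oscillatory integrals is the minimal exponent of the complexification. This determines the uniform exponents in the first dimension where they can differ from the individual ones. The main step is a normal form, according to which every germ with different real and complex thresholds has the shape of Varchenko's counterexample to Arnold's conjecture.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\par\bigskip\noindent
Let $f$ be a nonzero real analytic germ on $(\R^n,0)$ of multiplicity $d\ges1$. It has a real and a complex threshold
$$\aligned c_f^{\R}&:=\sup\bigl\{\de\ \big|\ |f|^{-\de}\ \text{is integrable near $0$ in $\R^n$}\bigr\},\\
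c_f&:=\sup\bigl\{\de\ \big|\ |f|^{-2\de}\ \text{is integrable near $0$ in $\C^n$}\bigr\}.\endaligned$$
We have $c_f\les c_f^{\R}$, and the inequality can be strict, see \cite{Sa3}. The {\it minimal exponent} $\at_f$ is the smallest root of $b_f(-s)/(1-s)$, where $b_f(s)$ is the local Bernstein-Sato polynomial. It satisfies $c_f=\min(\at_f,1)$.

Fix a polydisk $\Delta\subset\C^n$ with center $0$, sufficiently small depending on $f$. Let $\A$ be the Banach space of bounded holomorphic functions on $\Delta$ which are real on $\Delta\cap\R^n$. We call $f$ {\it $\de$-stable} if, for some neighborhood $U$ of $0$ in $\R^n$, the function
$$\A\ni g\longmapsto\int_U|g|^{-\de}dx
\leqno(1)$$
is finite and continuous at $f$. We denote by $\beta_f$ the supremum of the $\de$ for which there are $U$, a neighborhood $\NN$ of $f$ in $\A$, and a constant $C$ with
$$\Bigl|\int e^{i\la g}\chi\,dx\Bigr|\les C\,\|\chi\|_{C^n}\,\la^{-\de}\qquad\bigl(g\in\NN,\ \chi\in C_c^{\infty}(U),\ \la\ges1\bigr).
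\leqno(2)$$
The problem of uniform estimates, which goes back to Arnold \cite{Ar}, is this.

\hd{Question 1.} For which $\de$ is $f$ $\de$-stable, and what is the value of $\beta_f$\,?
\medskip

Arnold conjectured that the exponent which is valid for $f$ itself is also valid uniformly. This was proved for simple singularities by Duistermaat \cite{Du}, and for $n=2$ by Karpushkin \cite{Ka}. Varchenko \cite{Va} disproved it for $n=3$. In that dimension Phong, Stein and Sturm \cite{PSS} showed that integrability still implies stability when $\de<2/d$. For integrals over $\C^n$, stability holds in all dimensions by Demailly and Koll\'ar \cite{DK}, see also \cite{PS}.

We answer Question~1 for every germ in three variables.

\hd{Theorem 1.} {\it Assume $n\les3$ and $\de>0$. Then $f$ is $\de$-stable if and only if $\de<c_f$. For $\de>c_f$ and any $U$, the function $(1)$ is unbounded on every neighborhood of $f$.}

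\hd{Theorem 2.} {\it Assume $n\les3$ and $d\ges2$. Then $\beta_f=\at_f$.}
\medskip

The critical point need not be isolated, and no nondegeneracy is assumed. In particular the uniform exponents depend only on the complexification of $f$.

The idea of bounding real uniform exponents by complex ones goes back to Varchenko, see \cite[Chapter 13]{AGV}. It gives the easier half of both theorems, and we include a proof in Proposition~(3.1). The main point of this paper is the converse: in three variables the complex exponent is always attained by {\it real} perturbations. This is deduced from a normal form. For $k\ges1$, set
$$q_k:=x^2+y^2+z^{2k}.$$
Let $w(h)$ be the order of $h\in\R\{x,y,z\}$ for the weights $(k,k,1)$. The {\it initial form} of $h$ is its part of weight $w(h)$.

\hd{Theorem 3.} {\it Assume $n\les3$ and $c_f<c_f^{\R}$. Then $n=3$, and there are real analytic coordinates $x,y,z$, an integer $k\ges1$, and $\ph\in\R\{x,y,z\}$ with initial form $q_k$ such that one of the following holds.
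\begin{itemize}
\item[(a)] $f$ is divisible by $\ph^m$, where $m=1/c_f$.
\item[(b)] There are $\si\in\Q_{>0}$ and $h_0,\dots,h_M\in\R\{x,y,z\}$ with
$$f=\sum_{i=0}^Mh_i\,\ph^i,\qquad\min_i\bigl(w(h_i)+i(2k+\si)\bigr)=\frac{2k+1+\si}{c_f}.$$
\end{itemize}
In both cases the initial form of $f$ is divisible by $q_k^m$ for an integer $m\ges1/c_f$ satisfying $2m\les d<3m$.}
\medskip

Varchenko's example is a deformation of $q_2^2$ plus terms of high order, in which the real zero set of $q_2$ opens up into a surface. Theorem~3 says that there is no other source of instability in three variables. Together with Theorem~1 it gives the following criterion, which contains the range $\de<2/d$ of \cite{PSS}.

\hd{Corollary 1.} {\it Assume $n=3$ and $0<\de<c_f^{\R}$. Then $f$ is $\de$-stable unless, in some real coordinates and for some $k$, the initial form of $f$ is divisible by $q_k^m$ with $m\ges1/\de$ and $2m\les d<3m$.}
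\medskip

To prove Theorem~3, we take a divisor which computes $c_f$ and is invariant under complex conjugation, and follow its centers under blow-ups. The first center which is not real turns out to be a conic without real points. Invariants of binary forms then show that the preceding centers lie on a smooth curve, and this produces the weights $(k,k,1)$. The argument uses $n\les3$ in an essential way, and we do not settle Question~1 for $n\ges4$. We also make no assertion about (2) at the endpoint $\de=\at_f$.

Section~1 collects the tools. Section~2 contains the proof of the normal form. Theorems~1 and 2 are proved in Section~3, and Section~4 gives a family of examples.

\sect{\S1. Preliminaries}
We state here the known results which are used later, and prove two short lemmas.

\hd{1.1.~Complex exponents.} The threshold of a holomorphic germ is at least that of any nonzero restriction to a submanifold, see \cite[Proposition 2.2]{DK}. We have $c_f\les n/d$ and $c_{g+h}\les c_g+c_h$, see \cite[Theorem 2.9]{DK}. So the Taylor polynomial $P$ of $f$ of degree $N\ges d$ satisfies
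$$c_P\ges c_f-n/N.
\leqno(1.1.1)$$

The equality $c_f=\min(\at_f,1)$ is \cite[Theorem 10.6]{Ko2}. By \cite{Sa1}, we have $\at_f>1$ if and only if $f$ is reduced and $f^{-1}(0)\subset\C^n$ has rational singularities. A curve with rational singularities is smooth, and a rational surface singularity in $\C^3$ has multiplicity at most $2$. Hence
$$\text{if $n\les3$, $d\ges2$ and $\at_f>1$, then $(n,d)=(3,2)$.}
\leqno(1.1.2)$$
Adding the square of a new variable raises the minimal exponent by $1/2$, see \cite{Sa2}.

\hd{1.2.~Real divisors.} Set $X:={\rm Spec}\,\R\{x_1,\dots,x_n\}$, $Z:={\rm div}\,f$, and $c:=c_f$. For a prime divisor $F$ over $X$, let $A(F)$ be its log discrepancy, and set
$$a(F):=A(F)-c\ord_Ff.$$
Take a log resolution $\pi:Y\to X$ of $Z$, obtained by blow-ups with centers over $Z$. Each irreducible component $D_i$ of $\pi^*Z$ is regular, although $D_i\otimes_{\R}\C$ may be disconnected. Set $N_i:=\ord_{D_i}f$. Then $c=\min_iA(D_i)/N_i$, and $a(F)\ges0$ for all $F$. The change of variables formula on the real points of $Y$ shows that $c\les c_f^{\R}$, and that $|f|^{-\de}$ is not integrable near $0$ for $\de=c_f^{\R}$. Clearly $c_f^{\R}\les n/d$.

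Let $W$ be a closed point or an irreducible curve on a proper birational model of $X$ which is regular at the generic point of $W$. Assume that the function field of $W$ is formally real, that is, $-1$ is not a sum of squares in it. Then $W$ is a real point, or a complete curve over $\R$ with infinitely many real points, or a curve germ with normalization ${\rm Spec}\,\R\{t\}$. In each case the divisor $E$ obtained by blowing up $W$ has a Zariski dense set of real points over any neighborhood of $0$. At a general one, $|f|^{-\de}dx$ has the exponent $A(E)-1-\de\ord_Ef$ along $E$. Therefore
$$a(E)>0\quad\text{if}\quad c<c_f^{\R}.
\leqno(1.2.1)$$

\hd{1.3.~Lemma.} {\it There is a prime divisor $F$ over $X$ such that $a(F)=0$ and $-1$ is not a square in the function field of $F$.}
\par\medskip\noindent
{\it Proof.} We use the standard tie-breaking argument. There is a $\Q$-divisor $H=\sum_ih_iD_i$ with all $h_i>0$ such that $-H$ is $\pi$-ample. Since ampleness is an open condition, we may assume that the $h_i/N_i$ are distinct. For a small rational $\ep>0$, the minimum
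$$\de:=\min_i\,(A(D_i)-\ep h_i)/N_i$$
is positive and is attained by a single component $F$, and $a(F)=0$. Set
$$\Gamma:=\sum_i\bigl(\de N_i+\ep h_i+1-A(D_i)\bigr)D_i.$$
Then $\pi_*\Gamma$ is effective, and $-(K_Y+\Gamma)\equiv-\ep H$ is $\pi$-ample. Under these conditions the Koll\'ar-Shokurov theorem \cite[Theorem 17.4]{Ko1}, applied to the complexification, says that the union of the components of $\Gamma$ with coefficient at least $1$ is connected near $\pi^{-1}(0)$. This union is $F\otimes_{\R}\C$. Being regular and connected, it is irreducible. The lemma follows.

\hd{1.4.~Inversion of adjunction.} Let $y$ be a regular point of codimension $2$ on a birational model $X'$ of $X$. Let $E$ be a prime divisor containing $y$ and regular there, and $Z'$ an effective divisor not containing $E$. Set $\mu:=\ord_y(Z'|_E)$. If $c\mu\les1$, then $(X',E+cZ')$ is log canonical at $y$, see \cite[Theorems 17.6--7]{Ko1}. We will use the following consequence:
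$$\aligned&\text{if $b<1$, and a divisor centered at $y$ has log discrepancy $0$}\\ &\text{with respect to $(X',bE+cZ')$, then $c\mu>1$.}\endaligned
\leqno(1.4.1)$$

\hd{1.5.~Binary forms.} We view a polynomial $P(\xi)$ of degree at most $e$ as a binary form of degree $e$, so that it has $e$ roots on $\PP^1$ if it is nonzero. An ${\rm SL}_2$-invariant $I$ which is homogeneous of degree $\gamma$ in the coefficients satisfies
$$I\bigl(P(u_0+u_1\xi)\bigr)=u_1^{\gamma e/2}\,I(P).
\leqno(1.5.1)$$
By a theorem of Hilbert, if $P\ne0$ has no root of multiplicity greater than $e/2$, then $I(P)\ne0$ for some such $I$ with $\gamma>0$, see \cite[Chapter 4, \S1]{MFK}.

\hd{1.6.~Lemma.} {\it The ring $B:=\R[x,y,z]/(q_k)$ is factorial.}
\par\medskip\noindent
{\it Proof.} The element $z$ is prime, since $B/(z)=\R[x,y]/(x^2+y^2)$ is a domain. With $\xi=x/z^k$ and $\eta=y/z^k$, we have
$$B[z^{-1}]=B_0[z^{\pm1}],\qquad B_0:=\R[\xi,\eta]/(\xi^2+\eta^2+1).$$
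Here ${\rm Spec}\,B_0$ is the complement of one closed point in a smooth conic without real points. All closed points of this conic have degree $2$, and so are linearly equivalent. Thus $B_0$ is a principal ideal domain, and Nagata's criterion applies.

\hd{1.7.~Stationary sets.} By a box we mean a product of bounded intervals. Let $Q\subset\R^n$ be a box, and $P$ a real polynomial of degree at most $N$. A theorem of Basu, Guo, Zhang and Zorin-Kranich \cite[Theorem 1.1]{BGZZ} gives, after an affine change of variables,
$$\Bigl|\int_Qe^{i\la P}dx\Bigr|\les C_{n,N}\,\sup_{s\in\R}\,\vol\bigl\{x\in Q\ \big|\ |P(x)-s|\les\la^{-1}\bigr\}\qquad(\la>0).
\leqno(1.7.1)$$

\sect{\S2. Proof of the normal form}
This section is devoted to Theorem~3. Throughout it we assume $n\les3$ and $c<c_f^{\R}$.

\hd{2.1.~The sequence of centers.} Take $F$ as in Lemma~(1.3), and set $v:=\ord_F$. Starting from $X_0:=X$, let $X_{i+1}\to X_i$ be the blow-up of the center of $v$. We only consider $X_i$ near the generic point of this center, where it is regular. Let $(\OO_i,\mm_i)$ be the local ring at that point, with dimension $r_i$ and residue field $L_i$. By a lemma of Zariski, $\OO_i$ is the valuation ring of $v$ after finitely many steps, see \cite[Proposition 3]{Ab}. The $L_i$ form an increasing sequence of fields in which $-1$ is not a square.

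Let $E_{i+1}\cong\PP^{r_i-1}_{L_i}$ be the exceptional divisor over $\mm_i$. Let $f_i\in\OO_i$ be the strict transform of $f$, and $d_i$ its multiplicity, so that $d=d_0\ges d_1\ges\cdots$. Set $b_i:=1-a(E_i)$. The crepant pull-back of $cZ$ to $\OO_i$ is $c\,{\rm div}f_i+\sum_sb_sE_s$, where the sum runs over the exceptional divisors containing the center. These have normal crossings, and with the same sum we have
$$b_{i+1}=c\,d_i-(r_i-1)+\sum_sb_s.
\leqno(2.1.1)$$

\hd{2.2.~The case where $F$ is a divisor on $X$.} Here $f$ is divisible by $\ph^m$, with $\ph$ irreducible over $\C$ and $c=1/m$. Then $c_{\ph}^{\R}\ges m\,c_f^{\R}>1$. So $1/|\ph|$ is integrable near $0$, and by Fubini's theorem $\ph$ cannot change sign there. We may assume $\ph\ges0$. Its multiplicity is even, and is smaller than $n$ since $c_{\ph}^{\R}>1$. Hence $n=3$, and $\ph=x^2+h(y,z)$ with $h\ges0$ in suitable coordinates.

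If $h$ vanished to order at least $4$, we would have $\ph=O(r^4)$ on the box $|x|\les r^2$, $|y|,|z|\les r$, whose volume is $8r^4$. This would give $c_{\ph}^{\R}\les1$. So we may assume $h=y^2+h_1(z)$ with $h_1\ges0$. Here $h_1\ne0$, because $x^2+y^2$ has real threshold $1$. Thus $\ph=q_k$ after a change of $z$, and we are in case (a). Moreover $2m\les d$, and $1/m<c_f^{\R}\les3/d$ gives $d<3m$.

{\it From now on we assume that $F$ is exceptional over $X$.} Since $a(F)=0$, it follows from (1.2.1) that some $L_i$ is not formally real. Let $j$ be the first such index. The center of $v$ on $X$ is the origin or a curve germ. In the latter case its normalization is $\R\{t\}$ rather than $\C\{t\}$, since $-1$ is not a square in $L_0$. Hence $j\ges1$, and (1.2.1) gives
$$b_i<1\qquad(1\les i\les j).
\leqno(2.2.1)$$

\hd{2.3.~Proposition.} {\it We have $n=3$, the centers on $X_0,\dots,X_{j-1}$ are real points, and $b_i>0$ for $1\les i\les j$. The center $W$ on $X_j$ is a smooth conic in $E_j\cong\PP^2_{\R}$ without real points. Its multiplicity $m$ in the divisor of $f_j|_{E_j}$ satisfies}
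$$cm>1,\qquad2m\les d_i<3m\quad(0\les i<j).
\leqno(2.3.1)$$
\par\noindent
{\it Proof.} Every linear subspace of $E_j=\PP^{r_{j-1}-1}_{L_{j-1}}$, including $E_j$ itself, has a formally real function field. If $r_{j-1}=3$, then $W$ is not a closed point, since $L_j$ is neither $\R$ nor $\C$. So $W$ is in any case a hypersurface in $E_j$, of some degree $e\ges2$. The earlier exceptional divisors meet $E_j$ in hyperplanes, and do not contain $W$. Thus (1.4.1) and (2.2.1) give $cm>1$.

The divisor of $f_j|_{E_j}$ has degree $d_{j-1}$. Hence
$$d_i\ges d_{j-1}\ges em,\qquad c\,d_i>2\qquad(i<j).$$
By induction on $i$, formula (2.1.1) yields $b_{i+1}>3-r_i\ges0$ for $i<j$. In view of (2.2.1), this forces $r_i=3$. So $n=3$, and the centers are real points. Now $b_1=c\,d-2<1$ implies $d<3/c<3m$, and therefore $e=2$. The conic $W$ is irreducible over $\C$, so it is smooth. It has no real point, since $L_j$ is not formally real. This proves the proposition.

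\hd{2.4.~Centers on a smooth curve.} Set $w:=\ord_{E_j}$ and $\nu_i:=w(\mm_i)$ for $i<j$, so that $\nu_{j-1}=1$. Suppose that $t,s_1,s_2$ are real coordinates at the center on $X_i$ with $w(t)=1$, and set $l:=j-i$. At each of the remaining blow-ups, $t$ is an element of smallest value in the maximal ideal. So the next center lies in the chart obtained by dividing the other two coordinates by $t$. Consequently there are real polynomials $p_1,p_2$ without constant term such that
$$s_1=p_1(t)+\xi\,t^l,\qquad s_2=p_2(t)+\eta\,t^l,
\leqno(2.4.1)$$
where $\xi,\eta$ restrict to affine coordinates on the plane $E_j$. In particular $w$ is the monomial valuation with weights $(1,l,l)$ for $t$, $s_1-p_1(t)$, $s_2-p_2(t)$. After the substitution (2.4.1), a nonzero power series $g$ becomes $t^{w(g)}(P+O(t))$ for a nonzero polynomial $P(\xi,\eta)$. We call $P$ the {\it leading coefficient} of $g$.

\hd{2.5.~Proposition.} {\it We have $\nu_0=1$.}
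\par\medskip\noindent
{\it Proof.} Assume the contrary, and let $i$ be the largest index with $\nu_i\ges2$. Set
$$\nu:=\nu_i,\qquad e:=d_i,\qquad l:=j-i-1\ges1,\qquad N:=w(f_i).$$
Choose real coordinates $x,y,z$ at the center on $X_i$ such that the next center is the direction $x=y=0$. Then $z$, $y/z$, $x/z$ are coordinates at the next center, and $w(z)=\nu$. Since $\nu_{i+1}=1$, a general linear change of $x,y$ ensures that $w(y/z)=1$, and that the tangent cone of $f_i$ does not contain the plane $y=0$. After adding a general multiple of $x$ to $z$, the tangent cone does not contain the $x$-axis. Multiplying by a unit, we may thus assume that $f_i$ is a Weierstrass polynomial of degree $e$ in $x$.

We apply (2.4) on $X_{i+1}$ with $t=y/z$. This gives the substitution
$$z=p_2(t)+\eta\,t^l,\qquad y=tz,\qquad x=z\,p_1(t)+z\,t^l\xi.
\leqno(2.5.1)$$
Here $\nu=\min(\ord_tp_2,\,l)\les l$. The leading coefficient of $z$ is a nonzero real polynomial in $\eta$ of degree at most $1$, so it has no nonreal root. The log discrepancy of $E_j$ over $X_{i+1}$ is $2l+1$, and hence that over $X_i$ is $2(\nu+l)+1$. Since $a(E_j)>0$ and the $b_s$ are positive, we get $cN<2(\nu+l)+1$. With $cm>1$, this implies
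$$N<2m(\nu+l)+m.
\leqno(2.5.2)$$
We will derive the opposite inequality by eliminating $x$.

Let $P(\xi,\eta)$ be the leading coefficient of $f_i$. It has degree at most $e$ in $\xi$, and is divisible exactly by $q^m$, where $q$ is the affine equation of $W$. As $W$ has no real point, we may write
$$q=(\xi-\ell(\eta))^2+\kappa\,(\eta-\theta)(\eta-\overline{\theta})\qquad(\deg\ell\les1,\ \kappa>0,\ \theta\notin\R).$$
Regard $P$ as a binary form of degree $e$ in $\xi$. For general $\eta$, it has two roots of multiplicity $m\les e/2$. Its other roots, including $\infty$, have total multiplicity $e-2m<m$. By (1.5), there is an invariant $I$ of some degree $\gamma>0$ such that the polynomial $I(P)\in\C[\eta]$ is nonzero.

Put $\eta=\theta+s^2$ and $\xi=\ell(\eta)+s\xi'$. Then $P$ becomes divisible by $s^{2m}$. By (1.5.1), $s^{\gamma e/2}I(P)$ is therefore divisible by $s^{2m\gamma}$. The same holds at $\overline{\theta}$, so that
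$$\ord_{\theta}I(P)+\ord_{\overline{\theta}}I(P)\ges\gamma\,(2m-e/2).
\leqno(2.5.3)$$

Now set $J:=I(f_i)\in\C\{y,z\}$. From (1.5.1) and (2.5.1) we obtain
$$(z\,t^l)^{\gamma e/2}J=t^{\gamma N}\bigl(I(P)+O(t)\bigr).$$
Hence $J\ne0$ and
$$w(J)=\gamma N-\gamma e(\nu+l)/2.
\leqno(2.5.4)$$
Let $\mu$ be the multiplicity of $J$, and write $J(tz,z)=z^{\mu}J_1(t,z)$. The leading coefficient of $J_1$ is a polynomial in $\eta$, of degree $r$, say. It has the same orders at $\theta$ and $\overline{\theta}$ as $I(P)$. So (2.5.3) gives
$$r\ges\gamma\,(2m-e/2).
\leqno(2.5.5)$$

Expand $J_1$ in $t$ and $z':=z-p_2(t)$. Every monomial $t^{\alpha}z'^{\beta}$ which occurs satisfies $\alpha+l\beta\ges w(J_1)$. Equality holds for one with $\beta=r$, so $w(J_1)\ges lr$. On the line $z=0$ we have $\ord_tz'\ges\nu$. Since $\nu\les l$, each of these monomials vanishes there to order at least
$$\alpha+\nu\beta\ges(\nu/l)(\alpha+l\beta)\ges\nu r.$$
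But $J_1(t,0)$ is a nonzero polynomial of degree at most $\mu$. Thus $\mu\ges\nu r$, and
$$w(J)=\nu\mu+w(J_1)\ges(\nu^2+l)\,r.$$
Combining this with (2.5.4) and (2.5.5), we find
$$N\ges\tfrac{e}{2}(\nu+l)+\bigl(2m-\tfrac{e}{2}\bigr)(\nu^2+l)=2m(\nu+l)+\bigl(2m-\tfrac{e}{2}\bigr)(\nu^2-\nu).$$
The last term exceeds $m$, because $e<3m$ and $\nu\ges2$. This contradicts (2.5.2), and the proposition is proved.

\hd{2.6.~End of the proof of Theorem 3.} Set $k:=j$. By Proposition~(2.5) and (2.4), there are real coordinates $x,y,z$ on $X$ for which $w$ has weights $(k,k,1)$. The conic $W$ is defined by a positive definite quadratic form in $x,y,z^k$. Completing squares and rescaling, we may assume that this form is $q_k$. The initial form of $f$ is then divisible by $q_k^m$, and the last assertion of the theorem follows from (2.3.1).

It remains to prove (b). The argument is analogous to the construction of adapted coordinates in \cite{Va}. Let $\ph\in\R\{x,y,z\}$ have initial form $q_k$. Then $z$ and $\ph/z^{2k}$ are regular parameters of the two-dimensional ring $\OO_j$. So the positive integer $v(\ph/z^{2k})$ is at most the log discrepancy of $F$ over $X_j$. We choose $\ph$ so that $v(\ph)$ is maximal, and set
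$$\si:=v(\ph/z^{2k})/v(z).$$
Let $w_{\si}$ be the monomial valuation of $\OO_j$ with weights $(1,\si)$ for these parameters. It is proportional to $\ord_{E'}$, where $E'\cong\PP^1_{L_j}$ is the exceptional divisor of the corresponding weighted blow-up. As $A(E_j)=2k+1$, the log discrepancy of $w_{\si}$ over $X$ is $2k+1+\si$. Hence
$$c\,w_{\si}(f)\les2k+1+\si.
\leqno(2.6.1)$$

Take $M>w_{\si}(f)$. Repeated Weierstrass division by $\ph$ gives $f=\sum_{i=0}^Mh_i\ph^i$, where $h_i$ has degree at most $1$ in $x$ for $i<M$. If such an $h_i$ is nonzero, its initial form has a nonzero class $\overline{h}_i$ in the ring $B$ of Lemma~(1.6). So $h_i/z^{w(h_i)}$ is a unit of $\OO_j$. It follows that
$$w_{\si}(f)=\min_i\bigl(w(h_i)+i(2k+\si)\bigr),$$
and that the initial form of $f$ with respect to $w_{\si}$ is
$$\Phi=\sum_i\overline{h}_i\,u^i\in B[u].$$
Here $u$ is the class of $\ph$, of weight $2k+\si$, and the sum runs over the indices attaining the minimum. We have to show that (2.6.1) is an equality.

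Suppose it is strict, that is, $a(E')>0$. Then $F\ne E'$. By the choice of $\si$, the center of $v$ on the weighted blow-up is a closed point of $E'$ different from the two toric points. The weighted blow-up is regular there. This point corresponds to an irreducible homogeneous element $G\in L_j[z^{\pm1}][u]$ of positive degree in $u$. By (1.4.1), the exponent $\mu$ of $G$ in $\Phi$ satisfies $c\mu>1$.

The ring $L_j[z^{\pm1}]$ is the localization of $B$ at its nonzero homogeneous elements. Since $B$ is factorial, we may take $G$ to be a primitive homogeneous polynomial in $B[u]$. Then $G^{\mu}$ divides $\Phi$ in $B[u]$ by Gauss's lemma. So the weight of $G$ is at most
$$w_{\si}(f)/\mu<c\,w_{\si}(f)<2k+1+\si.$$
Any monomial divisible by $u$, other than $u$ itself, has weight at least $2k+1+\si$. Thus $G=u-\overline{g}$ up to a constant factor, where $g\in\R[x,y,z]$ is homogeneous of weight $2k+\si$. Now $\ph-g$ has initial form $q_k$. Moreover $(\ph-g)/\ph$ vanishes at the center of $v$, so that $v(\ph-g)>v(\ph)$. This contradicts the choice of $\ph$, and completes the proof of Theorem~3.

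\sect{\S3. Proofs of the main theorems}
We begin with the upper estimates, which hold in any dimension.

\hd{3.1.~Proposition.} {\it Let $0<\de<c_f$. There are a cube $U$ with center $0$, a neighborhood $\NN$ of $f$ in $\A$, and a constant $C$ such that $(2)$ holds and}
$$\vol\bigl\{x\in U\ \big|\ |g(x)|\les t\bigr\}\les C\,t^{\de}\qquad(g\in\NN,\ t>0).
\leqno(3.1.1)$$
\par\noindent
{\it Proof.} It suffices to consider small $t$ and large $\la$. Let $P_0$ be the Taylor polynomial of $f$ of degree $N$. By (1.1.1), for large $N$ there are $\de',\de''$ with
$$\de+2n/N<\de'<\de''<c_{P_0}.$$
Let $V$ be the space of real polynomials of degree at most $N$, with a fixed norm. Choose an integer $p\ges\dim V/(\de''-\de')$, and consider the function
$$G(x^{(1)},\dots,x^{(p)},P):=P(x^{(1)})\cdots P(x^{(p)})\quad\text{on}\quad(\R^n)^p\times V.$$
Its restriction to $P=P_0$ has complex threshold $c_{P_0}$ at the origin. By (1.1) and (1.2), $|G|^{-\de''}$ is therefore integrable on $U_0^p\times V_1$ for some balls $U_0$ and $V_1$ with centers $0$ and $P_0$. Let $V_0$ be the ball with center $P_0$ and half the radius of $V_1$.

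For $P\in V_0$, set $S:=\{x\in U_0\mid|P(x)|\les t\}$. If $\|P'-P\|\les t$, then $|P'|\les Ct$ on $S$. Integrating $|G|^{-\de''}$ over $S^p$ and these $P'$, we get $(\vol S)^p\,t^{\dim V}\les Ct^{p\de''}$. Thus
$$\vol\bigl\{x\in U_0\ \big|\ |P(x)|\les t\bigr\}\les C\,t^{\de'}\qquad(P\in V_0).
\leqno(3.1.2)$$

Let $P_{g,y}\in V$ be the Taylor polynomial of $g$ at a point $y$. By Cauchy's estimates, we can choose $U\subset U_0$, $\NN$ and $\ep>0$ such that, for $g\in\NN$, $x,y\in U$ and $|s|\les2\ep$,
$$P_{g,y}-s\in V_0,\qquad|P_{g,y}(x)|\les\ep,\qquad|g(x)-P_{g,y}(x)|\les C\,|x-y|^N.$$
Divide $U$ into $O(t^{-n/N})$ cubes of side at most $t^{1/N}$. On each of them, $g$ differs from some $P_{g,y}$ by $O(t)$. So (3.1.2) implies (3.1.1).

Next divide $U$ into $O(\la^{2n/N})$ cubes of side at most $\la^{-2/N}$. On each of them, $e^{i\la g}$ differs from some $e^{i\la P_{g,y}}$ by $O(\la^{-1})$. Let $Q\subset U$ be a box, and apply (1.7.1) to its intersections with these cubes. Only the values $|s|\les2\ep$ contribute, so (3.1.2) gives
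$$\Bigl|\int_Qe^{i\la g}dx\Bigr|\les C\bigl(\la^{2n/N-\de'}+\la^{-1}\bigr)\les2C\la^{-\de},$$
uniformly in $Q$. Finally, any $\chi\in C_c^{\infty}(U)$ is an integral of characteristic functions of boxes in $U$ against the density $\partial_1\cdots\partial_n\chi$. This proves (2).

\hd{3.2.~Proof of Theorem 1.} Let $\de<c$. Applying (3.1.1) with an exponent between $\de$ and $c$, we see that the $|g|^{-\de}$ with $g\in\NN$ are uniformly integrable on $U$. So $f$ is $\de$-stable by Vitali's theorem.

Let $\de\ges c$, and let $U$ be arbitrary. If $c=c_f^{\R}$, then $\int_U|f|^{-\de}dx=\infty$ by (1.2). Otherwise Theorem~3 applies. In case (a), write $f=\ph^mh$. The functions $(\ph-\ep)^mh$ tend to $f$ as $\ep\to0$. For small $\ep>0$ their integrals (1) are infinite, since $\ph-\ep$ changes sign near $0$ and $m\de\ges1$.

In case (b) we deform $\ph$ as in Varchenko's example. Set $N:=(2k+1+\si)/c$, and for small $r>0$ define
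$$\aligned g_r&:=\sum_{i=0}^Mh_i\,(\ph-r^{2k})^i,\\
\Omega_r&:=\bigl\{|x|,|y|\les2r^k,\ |z|\les2r,\ |\ph-r^{2k}|\les r^{2k+\si}\bigr\}\subset\R^3.\endaligned$$
Then $g_r\to f$ in $\A$ as $r\to0$. On $\Omega_r$ we have $|h_i|\les Cr^{w(h_i)}$, and hence $|g_r|\les Cr^N$.

The functions $r^{-2k}\ph(r^k\xi,r^k\eta,r\zeta)$ converge to $q_k$ in $C^1([-2,2]^3)$. So for $|\eta|,|\zeta|\les1/2$ they take the value $1$ at some $\xi\in[0,2]$, and they stay within $r^{\si}$ of $1$ on a $\xi$-interval of length at least $r^{\si}/C$. It follows that $\vol\Omega_r\ges r^{2k+1+\si}/C$. Therefore
$$\int_{\Omega_r}|g_r|^{-\de}dx\ges C^{-1}r^{N(c-\de)}.$$
For $\de>c$ the right-hand side tends to infinity. For $\de=c$ we apply Fatou's lemma on $U\setminus\Omega_r$. Since $\Omega_r$ shrinks to the origin, we obtain
$$\liminf_{r\to0}\int_U|g_r|^{-c}dx\ges\int_U|f|^{-c}dx+C^{-1}.$$
So $f$ is not $c$-stable. This completes the proof of Theorem~1.

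Corollary~1 follows as well. Indeed, if $\de<c_f^{\R}$ and $f$ is not $\de$-stable, then $c\les\de<c_f^{\R}$, and we can use the last assertion of Theorem~3.

\hd{3.3.~Proof of the inequality $\beta_f\ges\at_f$ in Theorem 2.} If $\at_f\les1$, this is Proposition~(3.1). Otherwise $(n,d)=(3,2)$ by (1.1.2). We use the Morse lemma with parameters. For $g$ near $f$ there are real analytic coordinates $(x',\zeta)\in\R^2\times\R$ with
$$g=h_g(x')\pm\zeta^2.
\leqno(3.3.1)$$
The coordinate change and $h_g$ are holomorphic on fixed complex neighborhoods of $0$, and depend continuously on $g$. Set $h:=h_f$. It is nonzero whenever $\at_f>1/2$, and it has a critical point at $0$. So (1.1) gives
$$\at_f=\at_h+\tfrac12=c_h+\tfrac12.
\leqno(3.3.2)$$
Integrating first in $\zeta$, we can write the integral in (2) as $\int e^{i\la h_g}\chi_{\la,g}\,dx'$. Van der Corput's lemma gives
$$\|\chi_{\la,g}\|_{C^2}\les C\la^{-1/2}\|\chi\|_{C^3}.$$
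The inequality now follows from Proposition~(3.1) for $h$.

\hd{3.4.~Proof of the inequality $\beta_f\les\at_f$ in Theorem 2.} We need two observations.

First, suppose that $\chi\ges0$ equals $1$ near $0$, that $0<\de<1$, and that $|\int e^{i\la g}\chi\,dx|\les C\la^{-\de}$ for $\la\ges1$. By complex conjugation and the trivial bound, the estimate holds with $|\la|^{-\de}$ for all real $\la\ne0$. Fourier inversion gives
$$\int e^{-(g/t)^2}\chi\,dx\les C\int_{\R}e^{-s^2/4}\,|s/t|^{-\de}ds\les C't^{\de}.
\leqno(3.4.1)$$
So for each $\de'<\de$ the integral of $|g|^{-\de'}$ near $0$ is finite, with a bound which is uniform in $g$ if $C$ is.

Second, we have
$$\beta_f\les n/d.
\leqno(3.4.2)$$
Indeed, assume (2), and fix $\chi$ equal to $1$ near $0$. Let $\psi\ges0$ be a nonzero smooth function with sufficiently small support around $0$. Then $|\la f|\les1$ on the support of $\psi(\la^{1/d}x)$, and so for large $\la$
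$$\Bigl|\int e^{i\la f}\,\psi(\la^{1/d}x)\,\chi\,dx\Bigr|\ges C^{-1}\la^{-n/d}.$$
By Fourier inversion for $\psi$, this integral is a superposition, with a Schwartz density in $\xi\in\R^n$, of the integrals in (2) with $g=f+\la^{1/d-1}\langle\xi,x\rangle$. Since $d\ges2$, these $g$ belong to $\NN$ for $|\xi|\les\la^{1/4}$ and large $\la$. The remaining $\xi$ give a rapidly decreasing contribution. So the integral is $O(\la^{-\de})$, which proves (3.4.2).

If $\at_f<1$, then $\at_f=c$. An inequality $\beta_f>c$ would then contradict the last assertion of Theorem~1, by (3.4.1).

Assume $\at_f\ges1$. Then $c=1$ and $2\les d\les n$. If $d=n$, then (3.4.2) is enough. So let $(n,d)=(3,2)$, and use (3.3.1) and (3.3.2). If $c_h=1$, then (3.4.2) is again enough. Suppose $c_h<1$ and $\beta_f>\at_f$. Take $g=f$ and
$$\chi\,dx=\chi_1(x')\,\chi_2(\zeta)\,dx'\,d\zeta,$$
where $\chi_1,\chi_2\ges0$ are equal to $1$ near $0$. The integral in $\zeta$ is asymptotic to a nonzero multiple of $\la^{-1/2}$. Hence $\int e^{i\la h}\chi_1\,dx'=O(\la^{-\de})$ for some $\de\in(c_h,1)$. By (3.4.1), this implies $c_h^{\R}>c_h$, which Theorem~3 excludes in two variables. This completes the proof of Theorem~2.

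\sect{\S4. Example}
The following variant of Varchenko's example shows that all values of $k$ and $\si$ occur in Theorem~3.

\hd{4.1.~Example.} Let $f:=q_k^m+z^p$, where $m\ges2$ and $p>2km$. Near $0$ in $\R^3$, this function is comparable to $q_k^m$. So
$$c_f^{\R}=\frac1m+\frac1{2km}.$$

At a nonzero complex point with $q_k=z=0$, the functions $q_k,z$ are part of a coordinate system. This gives $c_f\les1/m+1/p$. Conversely, the restriction of $q_k$ to the plane $z=0$ defines a node. So the divisor of $q_kz$ is log canonical by inversion of adjunction, and the ideal $(q_k^m,z^p)$ has threshold at least $1/m+1/p$. As this number is less than $1$, the same bound holds for $q_k^m+sz^p$ with general $s\in\C^*$. All these functions are equivalent up to a constant factor under weighted scaling. Thus
$$\beta_f=\at_f=c_f=\frac1m+\frac1p.$$
Condition (b) of Theorem~3 holds with $\ph=q_k$ and $\si=p/m-2k$.

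Here $2/d=1/m$. The range $2/d\les\de<c_f^{\R}$, which is not covered by \cite{PSS}, splits into the stable interval $[2/d,c_f)$ and the unstable interval $[c_f,c_f^{\R})$. Both are nonempty.

\hd{4.2.~Remark.} The perturbations in (3.2) form one-parameter analytic families, and the additional ones in (3.4) are linear functions. So Theorems~1 and 2 remain true if the neighborhoods of $f$ in $\A$ are replaced by all real analytic deformations of $f$ with finitely many parameters.

\end{document}
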